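\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hn}{\mathcal H^n}
\newcommand{\E}{\mathcal E}
\newcommand{\Good}{\mathcal G}
\newcommand{\uH}{\overline H}
\newcommand{\lH}{\underline H}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essliminf}{ess\,lim\,inf}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}
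\newcommand{\idea}[1]{\par\medskip\noindent\textbf{#1}}
\allowdisplaybreaks

\title[The Kellogg property for the $p$-parabolic equation]{The Kellogg property and the Dirichlet problem for the $p$-parabolic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Dirichlet problem for the $p$-parabolic equation is uniquely solvable in every bounded open subset of $\R^{n+1}$, for all $p>1$ and $n\ge1$. Each continuous boundary function is attained by exactly one bounded solution along forward paraboloids, outside a set of parabolic capacity zero. The parabolic Kellogg property follows: apart from a set of capacity zero, the irregular boundary points lie on countably many horizontal graphs, that is, sets on which
\[
|t-s|\le|x-y|^p.
\]
These graphs cannot be omitted or replaced by time slices. We also show that a compact set of finite $n$-dimensional parabolic Hausdorff measure is removable for bounded solutions if and only if it meets every horizontal graph in a null set.
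\end{abstract}

\keywords{boundary regularity, Kellogg property, parabolic capacity, Perron method, $p$-parabolic equation, removable set}
\subjclass[2020]{Primary 35K92; Secondary 28A75, 31C45, 35B65, 35K20}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

This paper concerns the Dirichlet problem for the $p$-parabolic equation
\begin{equation}\label{eq:main}
\partial_tu-\Delta_pu=0,\qquad \Delta_pu=\dv(|\nabla u|^{p-2}\nabla u),\qquad 1<p<\infty,
\end{equation}
in an arbitrary bounded open set $\Theta\subset\R^{n+1}$. Perron's method assigns a solution to every continuous function on $\partial\Theta$, but at irregular boundary points this solution may miss the prescribed value. Two questions therefore arise. How large can the set of irregular points be? Is the solution determined by the boundary values that it does attain?

For the Laplace and $p$-Laplace equations both answers are known. The irregular points form a set of capacity zero, which is the \emph{Kellogg property}, and a bounded solution that attains continuous data outside such a set is unique. Neither statement carries over literally to \eqref{eq:main}. If $B$ is a ball and $\Theta=B\times((0,1)\cup(1,2))$, then all points of $B\times\{1\}$ are irregular. This set has positive capacity, and a solution can be restarted there without affecting its limits at the regular points.

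Deciding whether one given point is regular is delicate. Avelin--Parviainen~\cite{AP26a}, continuing the work of Bj\"orn--Bj\"orn~\cite{BB26}, did so for the origin in the soda-can domains $\{0<-t<\theta|x|^l<\theta\}$. At the scale-invariant exponent $l=p$, the complement contains a backward paraboloid, and yet the origin is irregular when $p<2n/(n+1)$. The same authors then proved a Wiener criterion for $n\ge2$ and $p>2n/(n+1)$, $p\ne2$, see~\cite{AP26b}. To our knowledge, the two questions above have not been answered for any $p\ne2$.

We answer both for every $p>1$, without using a Wiener criterion. Irregular sets of positive capacity turn out to be horizontal in a precise sense, and on them the boundary values are still attained from the future.

\subsection{Main results}

Write $z=(x,t)$ and equip $\R^{n+1}$ with the metric
\[
d\bigl((x,t),(y,s)\bigr)=\max\{|x-y|,|t-s|^{1/p}\}.
\]
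Its balls are the cylinders $Q_r(z)=B_r(x)\times(t-r^p,t+r^p)$, and $\Hn$ denotes its $n$-dimensional Hausdorff measure. A property holds \emph{quasi-everywhere} (q.e.) if it fails only on a set of parabolic capacity zero, see Definition~\ref{def:cap}. The \emph{forward paraboloids} at $z$ are
\[
P_\theta(z)=\{(y,s):s-t>\theta|y-x|^p\},\qquad\theta>0.
\]
A set $Z$ is \emph{hidden from $z$} if for every $\theta>0$ there is $r>0$ with $Z\cap P_\theta(z)\cap Q_r(z)=\emptyset$. A function $u$ in $\Theta$ has \emph{forward limit} $c$ at $z$ if $\{|u-c|>\eps\}$ is hidden from $z$ for every $\eps>0$. In other words, $u\to c$ at $z$ within each $\Theta\cap P_\theta(z)$. The condition is void if $\Theta$ itself is hidden from $z$, as on the top of a cylinder.

In all statements, $n\ge1$, $1<p<\infty$, and $\Theta\subset\R^{n+1}$ is nonempty, bounded and open.

\begin{theorem}[The Dirichlet problem]\label{thm:dirichlet}
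For every $f\in C(\partial\Theta)$ there is exactly one bounded $p$-parabolic function in $\Theta$ that has forward limit $f(z)$ at quasi-every $z\in\partial\Theta$. It coincides with both the upper and the lower Perron solution of $f$.
\end{theorem}

Uniqueness requires no bound on the energy of the solution. To describe the irregular points, call a compact set $\Gamma$ a \emph{horizontal graph} if, for some $L>0$,
\begin{equation}\label{eq:graph}
|t-s|\le L|x-y|^p\qquad\text{for all }(x,t),(y,s)\in\Gamma.
\end{equation}
The projection $(x,t)\mapsto x$ is bi-Lipschitz on $\Gamma$, so $\Hn(\Gamma)$ is comparable to the Lebesgue measure of the projection.

\begin{theorem}[Kellogg property]\label{thm:kellogg}
The irregular boundary points of $\Theta$ are contained in the union of a set of capacity zero and countably many horizontal graphs with $L=1$.
\end{theorem}

The graphs cannot be dispensed with. Every horizontal graph of positive measure carries an irregular set of positive capacity for a suitable $\Theta$, and some of these graphs meet every time slice in a null set. This is shown in Proposition~\ref{prop:sharp}. Where the boundary contains no graph of positive measure, the Kellogg property holds in its elliptic form.

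\begin{corollary}[Moving lateral boundaries]\label{cor:lateral}
Suppose that in an open set $O$ the boundary $\partial\Theta$ is contained in $\{x_n=\psi(x',t)\}$, where $|\psi(x',t)-\psi(x',s)|\le C|t-s|^{1/p}$. Then quasi-every point of $\partial\Theta\cap O$ is regular.
\end{corollary}

Nothing is assumed about the dependence of $\psi$ on $x'$. For $2<p<n$, irregular points occur on such boundaries even when $\psi=-C|t|^{1/p}$, see~\cite{AP26b}.

The proofs rest on an analysis of the discontinuities of supersolutions. Here $\mu_u=\partial_tu-\Delta_pu$ denotes the Riesz measure of $u$.

\begin{theorem}[Jumps of supersolutions]\label{thm:jumps}
Let $u$ be a bounded weak supersolution in $\Theta$, taken with its lower semicontinuous representative \eqref{eq:rep}. For every $z=(x,t)\in\Theta$ outside a Borel set $N$ with $\Hn(N)=0$, there is $u^+(z)\ge u(z)$ such that, as $r\to0$,
\begin{gather*}
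u(x+ry,t+r^ps)\to u(z)\mathbf 1_{\{s<0\}}+u^+(z)\mathbf 1_{\{s>0\}}\quad\text{in }L^1_{\rm loc}(\R^{n+1}),\\
r^{-n}\mu_u(Q_r(z))\to|B_1|\bigl(u^+(z)-u(z)\bigr).
\end{gather*}
The jump set $J_u=\{z\in\Theta\setminus N:u^+(z)>u(z)\}$ is covered by countably many horizontal graphs.
\end{theorem}

A compact set $K$ is \emph{removable} if, for every open $O\supset K$, each bounded $p$-parabolic function in $O\setminus K$ extends to a $p$-parabolic function in $O$. The critical dimension for removability is $n$, and there we obtain a geometric characterization.

\begin{theorem}[Removable sets of critical dimension]\label{thm:removable}
For a compact set $K$ of $\sigma$-finite $\Hn$ measure, the following are equivalent:
\begin{enumerate}
\item $K$ has capacity zero;
\item $K$ is removable;
\item $\Hn(K\cap\Gamma)=0$ for every horizontal graph $\Gamma$.
\end{enumerate}
\end{theorem}

These theorems include the range $1<p\le2n/(n+1)$. They do not provide a test for the regularity of an individual point in that range.

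\subsection{Background}

For harmonic functions, the smallness of the irregular set is due to Kellogg and Evans, see~\cite{Doob84}. Its nonlinear counterpart comes from Hedberg--Wolff~\cite{HW83} and Kilpel\"ainen~\cite{Kil89}. The accompanying uniqueness theorem for bounded $p$-harmonic functions was proved by Bj\"orn--Bj\"orn--Shanmugalingam~\cite{BBS03}.

For the heat equation, the irregular set is known to be semipolar, and solutions can be described through fine limits or limits along Brownian paths~\cite{Doob84}. That theory relies on linearity and on the adjoint equation. Taylor--Watson~\cite{TW85} related polar sets to parabolic Hausdorff measures, and Hansen--Netuka~\cite{HN19} proved that sets of finite critical measure are semipolar. For $p=2$, our horizontal graphs belong to the parabolic Lipschitz graphs studied by Mattila~\cite{Mat22}. We have not found Theorems~\ref{thm:dirichlet}, \ref{thm:kellogg} and~\ref{thm:removable} in the literature even for the heat equation. Theorem~\ref{thm:jumps} is modelled on the Federer--Vol'pert theorem for functions of bounded variation~\cite{AFP00}. Theorem~\ref{thm:removable} has the form of David's theorem on analytic capacity~\cite{Dav98}, although the proofs are unrelated.

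The Perron method for \eqref{eq:main} was developed by Kilpel\"ainen--Lindqvist~\cite{KL96} and Bj\"orn--Bj\"orn--Gianazza--Parviainen~\cite{BBGP15}. The equality of the two Perron solutions for continuous data was proved in~\cite{AP26b} for all $p>1$. This part of Theorem~\ref{thm:dirichlet} is thus not new, but we obtain it independently, as a consequence of uniqueness. As in~\cite{AP26b}, we approximate capacitary potentials by penalization and use them as approximate barriers. Parabolic capacities were studied by Pierre~\cite{Pie83} and, in the nonlinear case, in \cite{DPP03,KKKP13,AKP15,MS25}. Their relation to removability is treated in~\cite{AS17,MS25}, and the new assertion in Theorem~\ref{thm:removable} is the equivalence with~(3). Cutoff functions whose time derivative is a divergence plus an integrable function are a standard tool in this theory.

\subsection{Ideas of the proofs}

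A backward paraboloid in the complement does not force regularity, so density arguments fail at individual points. We use instead that the energy $r^{-n}\iint_{Q_r(z)}|\nabla u|^p$ tends to zero at $\Hn$-almost every point. There, every blow-up of a bounded supersolution is a nondecreasing function of time alone, whatever the value of $p$.

\idea{Domination by the forward value.} The chain rule singles out the part $\mu_u^k$ of the Riesz measure that acts above the level $k$. If the spatial means of $u$ stay below $b<k$ throughout a cylinder, the Poincar\'e inequality bounds $\mu^k_u$ there by the energy. A stopping argument finds such cylinders on which the energy is also doubling. Hence $\mu_u^k$ does not charge Lebesgue null subsets of $\{u^+<b\}$. This gives Theorem~\ref{thm:jumps}.

\idea{Existence.} We show that the potential of height $a$ of a compact set has forward limit $a$ at quasi-every point of the set. If $F$ is a compact set of points with forward value below $b<k<a$, then the potential of $F$ never exceeds $k$. Its potentials of heights $a$ and $k$ therefore agree. For a linear equation this would force them to vanish. Here we subtract their approximations and obtain cutoff functions of small energy.

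\idea{Uniqueness.} The set where two solutions differ by more than $\eps$ is hidden from quasi-every boundary point. Up to capacity zero, it can therefore reach the boundary only along horizontal graphs. We cut these out with very flat cylinders. The spatial gradients of the cutoffs are small in $L^p$, and their time derivatives have the unfavorable sign only inside forward paraboloids.

\idea{Organization.} Section~\ref{sec:prelim} collects the basic tools. Theorem~\ref{thm:jumps} is proved in Section~\ref{sec:jumps}, and capacitary potentials are studied in Section~\ref{sec:potentials}. Section~\ref{sec:dirichlet} proves Theorems~\ref{thm:dirichlet} and~\ref{thm:kellogg} and Corollary~\ref{cor:lateral}. Section~\ref{sec:removable} deals with removability and sharpness.

\section{Preliminaries}\label{sec:prelim}

Put $A(q)=|q|^{p-2}q$, $p'=p/(p-1)$ and $m=1+\max\{p,p'\}\ge3$. By homogeneity, strict monotonicity and compactness, for every $\eps>0$ there is $C_\eps$ such that
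\begin{equation}\label{eq:mono}
|q-q'|^p+|A(q)-A(q')|^{p'}\le C_\eps\bigl(A(q)-A(q')\bigr)\cdot(q-q')+\eps\min\{|q|,|q'|\}^p.
\end{equation}

\begin{definition}[Supersolutions and $p$-parabolic functions]
A function $u$ with $u,|\nabla u|\in L^p_{\rm loc}$ is a \emph{(weak) supersolution} if the distribution $\mu_u=\partial_tu-\dv A(\nabla u)$ is nonnegative, and hence a Radon measure. It is \emph{$p$-parabolic} if it is continuous and $\mu_u=0$.
\end{definition}

All supersolutions below are bounded. Bounded solutions with a bounded right-hand side have continuous representatives \cite[Chapters~III and~IV]{DiB93}.

For $f\in C(\partial\Theta)$, the upper Perron solution $\uH f$ is the infimum of the $p$-superparabolic functions in $\Theta$ that are bounded below and have lower limit at least $f$ at every boundary point. The lower one is $\lH f=-\uH(-f)$. A point $z\in\partial\Theta$ is \emph{regular} if $\uH f$ tends to $f(z)$ at $z$ for all such $f$. We need only the following facts from \cite{KL96} and \cite[Section~2]{BBGP15}: continuous supersolutions are $p$-superparabolic, both Perron solutions are $p$-parabolic, and $\lH f\le\uH f$.

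We also use De Giorgi's lemma in the following form, see \cite[Chapter~3, Lemma~3.1]{DGV12} and~\cite{Liao21}.

\begin{proposition}[De Giorgi's lemma]\label{prop:DG}
For $\Lambda,\delta>0$ there is $\nu=\nu(n,p,\Lambda,\delta)\in(0,1)$ with the following property. If $u$ is a supersolution in $Q_r(z)$ with $|u|\le\Lambda$ and $|\{u<k\}\cap Q_r(z)|\le\nu|Q_r(z)|$, then $u\ge k-\delta$ a.e.\ in $Q_{r/2}(z)$.
\end{proposition}

Applied at Lebesgue points, this shows that we may take, as we always do,
\begin{equation}\label{eq:rep}
u(z)=\essliminf_{z'\to z}u(z').
\end{equation}

Let $w_1,\dots,w_l$ be bounded, with $|\nabla w_i|\in L^p_{\rm loc}$ and $\partial_tw_i=\dv G_i+g_i$, where $|G_i|\in L^{p'}_{\rm loc}$ and $g_i\in L^1_{\rm loc}$. Mollification in space and time gives, for $\Psi\in C^2(\R^l)$, the chain rule
\begin{equation}\label{eq:chain}
\partial_t\Psi(w)=\dv\Bigl(\sum_i\Psi_i(w)G_i\Bigr)-\sum_{i,j}\Psi_{ij}(w)\,G_i\cdot\nabla w_j+\sum_i\Psi_i(w)g_i.
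\end{equation}
For a supersolution $u$ and $\Phi_k(s)=(s-k)_+^3$, define
\begin{equation}\label{eq:muk}
\mu_u^k=\partial_t\Phi_k(u)-\dv\bigl(\Phi_k'(u)A(\nabla u)\bigr)+\Phi_k''(u)|\nabla u|^p.
\end{equation}
If the subscript $\eps$ denotes mollification, then $\mu_u^k$ is the distributional limit of $\Phi_k'(u_\eps)(\mu_u)_\eps$. Thus it is a measure with $0\le\mu_u^k\le C\mu_u$.

For a continuous, compactly supported $\psi\ge0$, let
\[
\E(\psi)=\inf\Bigl\{\iint\bigl(|\nabla\psi|^p+|G|^{p'}+|g|\bigr):\partial_t\psi=\dv G+g\Bigr\}.
\]

\begin{lemma}[Caccioppoli inequality]\label{lem:cacc}
Let $u$ be a supersolution in a neighborhood of $\supp\psi$, and let $|u|\le\Lambda$ and $\psi\le\Lambda$. Then
\[
\int\psi^m\,d\mu_u+\iint\psi^m|\nabla u|^p\le C(p,\Lambda)\,\E(\psi).
\]
\end{lemma}

\begin{proof}
Put $W=\Lambda+1-u\ge1$. Multiply the mollified equation by $W_\eps\psi_\eps^m$, integrate by parts, and insert $\partial_t\psi_\eps=\dv G_\eps+g_\eps$. Since $W_\eps\ge1$ and $\psi_\eps\to\psi$ uniformly, we get in the limit
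\[
\int\psi^md\mu_u+\iint\psi^m|\nabla u|^p\le m\iint\Bigl(W\psi^{m-1}A(\nabla u)\cdot\nabla\psi-\tfrac12G\cdot\nabla(W^2\psi^{m-1})+\tfrac12W^2\psi^{m-1}g\Bigr).
\]
The integrand on the right is at most a constant times
\[
\psi^{m-1}|\nabla u|^{p-1}|\nabla\psi|+\psi^{m-1}|\nabla u||G|+|\nabla\psi||G|+|g|.
\]
As $(m-1)p\ge m$ and $(m-1)p'\ge m$, Young's inequality absorbs the terms containing $\nabla u$.
\end{proof}

In particular, if $u$ is a supersolution in $Q_{2r}(z)$ and $|u|\le\Lambda$, then
\begin{equation}\label{eq:growth}
\mu_u(Q_r(z))+\iint_{Q_r(z)}|\nabla u|^p\le C(n,p,\Lambda)\,r^n.
\end{equation}

Fix a reference cylinder $D=B\times(T_1,T_2)$, with $B$ a ball, that contains the closures of the sets under consideration.

\begin{definition}[Capacity]\label{def:cap}
For open $O\subset D$, let
\[
\cp(O)=\sup\{\mu_w(O):w\text{ is a supersolution in }D,\ 0\le w\le1\}.
\]
For arbitrary $E\subset D$, let $\cp(E)$ be the infimum of $\cp(O)$ over open $O\supset E$.
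\end{definition}

This capacity is countably subadditive. It has the same null sets as the outer version of the nonlinear parabolic capacity of \cite{KKKP13,MS25}, see Remark~\ref{rem:cap}. By \eqref{eq:growth}, a set with $\Hn(E)=0$ has capacity zero and is null for every $\mu_u$.

We use two standard density facts for a Radon measure $\sigma$ and a Borel set $E$.
\begin{itemize}
\item[(D1)] If $\sigma(E)=0$, then $r^{-n}\sigma(Q_r(z))\to0$ for $\Hn$-a.e.\ $z\in E$.
\item[(D2)] If $r^{-n}\sigma(Q_r(z))\to0$ for all $z\in E$ and $E$ has $\sigma$-finite $\Hn$ measure, then $\sigma(E)=0$.
\end{itemize}
Finally, horizontal graphs arise through the classical cone criterion for rectifiability.

\begin{lemma}\label{lem:cone}
Let $S$ be bounded, and suppose that for each $z\in S$ there is $r>0$ with $S\cap P_1(z)\cap Q_r(z)=\emptyset$. Then $S$ is covered by countably many horizontal graphs with $L=1$, all contained in $\overline S$.
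\end{lemma}

\begin{proof}
For each integer $l\ge1$, split the set of points for which $r=1/l$ works into finitely many pieces of diameter less than $1/l$. No point of a piece lies in the paraboloid of another. Hence each piece, and so its closure, satisfies \eqref{eq:graph} with $L=1$.
\end{proof}

\section{Jumps of supersolutions}\label{sec:jumps}

In this section $u$ is a bounded supersolution in a bounded open set. We first define its forward value, then show that the Riesz measure cannot act above that value on a Lebesgue null set.

\subsection{Blow-ups at points of vanishing energy}

Fix $0\le\omega\in C_0^\infty(B_1)$ with integral one. For $z=(x,t)$ and small $r$, put
\[
\bar u_r(s)=\int u(x+ry,s)\omega(y)\,dy,\qquad
M(r)=\esssup_{|s-t|<r^p}\bar u_r(s),\qquad
e(r)=r^{-n}\iint_{Q_r(z)}|\nabla u|^p,
\]
and define
\[
u^+(z)=\liminf_{r\to0}M(r),\qquad u^*(z)=\limsup_{r\to0}M(r),\qquad \Good_u=\{z:e(r)\to0\}.
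\]
Since $M$ is lower semicontinuous in $(z,r)$, the functions $u^+$ and $u^*$ are Borel. They depend monotonically on $u$, and $u\le u^+$ by \eqref{eq:rep}. The complement of $\Good_u$ is a Lebesgue null set by the differentiation theorem. It is therefore $\Hn$-null, by (D1) for the measure $|\nabla u|^p\,dx\,dt$.

For $\rho\le r$, the equation gives $\bar u_\rho'(s)\ge-C\rho^{-n-1}\int_{B_r(x)}|\nabla u(y,s)|^{p-1}dy$ in the sense of distributions. By H\"older's inequality, there is a nondecreasing function $\beta$ with
\begin{equation}\label{eq:almost}
|\bar u_\rho(s)-\beta(s)|\le C(r/\rho)^{n+1}e(r)^{1/p'}\qquad\text{for a.e. }s\in(t-r^p,t+r^p).
\end{equation}
The Poincar\'e inequality on time slices gives
\begin{equation}\label{eq:poincare}
\iint_{Q_r(z)}|u(y,s)-\bar u_r(s)|^p\,dy\,ds\le Cr^p\iint_{Q_r(z)}|\nabla u|^p.
\end{equation}
For $|s-t|<(r/10)^p$, use \eqref{eq:almost} to compare $\bar u_{r/10}(s)$ with its mean over $(t+(r/10)^p,t+r^p)$, and then use \eqref{eq:poincare} to replace $\bar u_{r/10}$ by $\bar u_r$ in that mean. This yields
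\begin{equation}\label{eq:Mstep}
M(r/10)\le M(r)+C\bigl(e(r)^{1/p}+e(r)^{1/p'}\bigr).
\end{equation}

\begin{lemma}[Blow-ups]\label{lem:blowup}
Let $z\in\Good_u$. Every sequence $r_j\to0$ has a subsequence along which $u(x+r_jy,t+r_j^ps)$ converges in $L^1_{\rm loc}(\R^{n+1})$ to a nondecreasing function $U(s)$. Moreover:
\begin{enumerate}
\item $U(\lambda^p-)\le\liminf_jM(\lambda r_j)\le\limsup_jM(\lambda r_j)\le U(\lambda^p+)$ for every $\lambda>0$;
\item $U=u(z)$ on $(-\infty,0)$, and $u^+(z)\le U\le u^*(z)$ on $(0,\infty)$;
\item for every $c<u^+(z)$, the set $\{u<c\}$ is hidden from $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{eq:almost} and \eqref{eq:poincare} with $\rho=r=Rr_j$. They show that on each $Q_R(0)$ the rescaled functions differ by $o(1)$ in $L^1$ from uniformly bounded nondecreasing functions of $s$. Helly's theorem and a diagonal argument give $U$. The functions $s\mapsto\bar u_{\lambda r_j}(t+r_j^ps)$ converge to $U$ in $L^1_{\rm loc}$, and by \eqref{eq:almost} they are nondecreasing up to a locally uniform error $o(1)$. This proves (1), which implies the second half of (2).

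The rescaled functions are supersolutions with a common bound. By \eqref{eq:rep}, $U\ge u(z)$. If $U(s)>u(z)$ for some $s<0$, then $U\ge u(z)+3\delta$ in a cylinder centered at the origin, for some $\delta>0$. For large $j$, Proposition~\ref{prop:DG} gives $u\ge u(z)+\delta$ in a neighborhood of $z$. This contradicts \eqref{eq:rep} and completes the proof of (2).

If (3) fails, there are $r_j\to0$ and a bounded sequence $y_j$ with $u(x+r_jy_j,t+r_j^p)<c$. A corresponding blow-up satisfies $U\ge u^+(z)>c$ for $s>0$. Proposition~\ref{prop:DG}, applied to the rescaled functions in $Q_{1/2}(y_j,1)$, gives a contradiction.
\end{proof}

\subsection{Domination by the forward value}

Put $\sigma_u=(1+|\nabla u|^p)\,dx\,dt$. The inequality $u^+(z)<b$ gives information only along a sequence of scales. To use it in a covering argument, we move to scales at which a given measure is doubling.

\begin{lemma}[Good scales]\label{lem:scales}
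Let $\sigma$ be either $\sigma_u$ or $\sigma_u+\mu_u$. Let $z\in\Good_u$ and $u^+(z)<b<k$. Then there are arbitrarily small $\rho$ such that
\begin{equation}\label{eq:good}
\rho^{-p}\,|\{u\ge k\}\cap Q_\rho(z)|+\sigma(Q_\rho(z))\le C\sigma(Q_{\rho/10}(z)),
\end{equation}
where $C$ depends only on $n$, $p$ and $k-b$.
\end{lemma}

\begin{proof}
Choose $b'<b$ and arbitrarily small $r$ with $M(r)\le b'$. Put $r_l=10^{-l}r$, and let $i\ge0$ be the first index with
\[
\sigma(Q_{r_i}(z))\le10^{n+p+1}\sigma(Q_{r_{i+1}}(z)).
\]
It exists because $\sigma$ dominates Lebesgue measure. For $l\le i$, the choice of $i$ and \eqref{eq:growth} give
\[
e(r_l)\le r_l^{-n}10^{-(n+p+1)l}\sigma(Q_r(z))\le C10^{-l}.
\]
Also $e(r_l)\le\sup_{r'\le r}e(r')$, which tends to zero with $r$. By dominated convergence,
\[
\sum_{l<i}\bigl(e(r_l)^{1/p}+e(r_l)^{1/p'}\bigr)\to0\qquad\text{as }r\to0.
\]
For small $r$, \eqref{eq:Mstep} therefore gives $M(\rho)\le b$ with $\rho=r_i$. Now \eqref{eq:poincare} yields
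\[
(k-b)^p\,|\{u\ge k\}\cap Q_\rho(z)|\le C\rho^p\sigma(Q_\rho(z)),
\]
and \eqref{eq:good} follows from the choice of $i$.
\end{proof}

\begin{proposition}[Domination]\label{prop:dom}
Let $b<k$, and let $E\subset\{u^+<b\}$ be a Borel set of Lebesgue measure zero. Then $\mu_u^k(E)=0$.
\end{proposition}

\begin{proof}
Since $\mu_u^k\le C\mu_u$ vanishes on $\Hn$-null sets, we may assume that $E\subset\Good_u$. Let $O\supset E$ be open with $\sigma_u(O)<\eps$. For $z\in E$, choose $\rho$ as in Lemma~\ref{lem:scales} with $\sigma=\sigma_u$ and $Q_\rho(z)\Subset O$. Test \eqref{eq:muk} with a standard cutoff function. Since $\Phi_k(u)$ and $\Phi_k'(u)$ vanish where $u\le k$, Young's inequality gives
\[
\mu_u^k(Q_{\rho/2}(z))\le C\rho^{-p}|\{u>k\}\cap Q_\rho(z)|+C\iint_{Q_\rho(z)}|\nabla u|^p\le C\sigma_u(Q_{\rho/10}(z)),
\]
with $C$ independent of $z$ and $\rho$. By the $5r$-covering lemma, there are disjoint cylinders $Q_{\rho_i/10}(z_i)$ such that the $Q_{\rho_i/2}(z_i)$ cover $E$. Summing gives $\mu_u^k(E)\le C\eps$.
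\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jumps}]
For rational $b<k$, let
\[
E=\{z\in\Good_u:u^+(z)<b,\ u^*(z)>k\}.
\]
At $z\in E$, Lemma~\ref{lem:blowup} provides a blow-up with $U<b$ on $(-\infty,0)$ and $U(1+)>k$. Thus $z$ is not a Lebesgue point of $u$. It follows that $|E|=0$, and $\mu_u^k(E)=0$ by Proposition~\ref{prop:dom}.

Rescale $\mu_u^k$ along this blow-up and divide by $r_j^n$. Since $z\in\Good_u$, the last two terms in \eqref{eq:muk} tend to zero as distributions. Hence the rescaled measures converge to $\partial_s\Phi_k(U)\ne0$, and
\[
\limsup_{r\to0}r^{-n}\mu_u^k(Q_r(z))>0\qquad\text{for every }z\in E.
\]
By (D1), $\Hn(E)=0$.

Let $N$ be the union of these sets $E$ and the complement of $\Good_u$. Outside $N$ we have $u^+=u^*$, so Lemma~\ref{lem:blowup}(2) identifies every blow-up with the stated step function. The rescaled Riesz measures then converge to $(u^+(z)-u(z))\,dy\otimes\delta_0$. This measure does not charge $\partial Q_1(0)$, which gives the density formula.

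Finally, $J_u$ is covered by the sets $\{z\in\Good_u:u(z)<c<u^+(z)\}$ with $c$ rational. By Lemma~\ref{lem:blowup}(3), each of them satisfies the hypothesis of Lemma~\ref{lem:cone}.
\end{proof}

\section{Forward limits of capacitary potentials}\label{sec:potentials}

\subsection{Construction by penalization}

Let $a>0$, and let $V\ge0$ be bounded with compact support in $D$. Denote by $v=v[V,a]$ the solution of
\[
\partial_tv-\Delta_pv=V(a-v)\quad\text{in }D
\]
with zero initial and lateral values. It exists by the theory of monotone operators \cite[Chapter~2]{Lio69}, belongs to $L^p(T_1,T_2;W_0^{1,p}(B))$, and satisfies $0\le v\le a$. It is therefore a supersolution, and it is continuous on $\overline D$ by \cite[Chapters~III and~IV]{DiB93}. Testing with $v$ and using the Poincar\'e inequality gives
\begin{equation}\label{eq:energy}
\iint_D\bigl(v^p+|\nabla v|^p\bigr)\le Ca\,\mu_v(D).
\end{equation}
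Let $v'=v[V',a']$ and $\delta\ge0$. Testing the difference of the equations with $(v-v'-\delta)_+$ shows that
\begin{equation}\label{eq:compare}
v\le v'+\delta\ \text{ on }\supp V\quad\Longrightarrow\quad v\le v'+\delta\ \text{ in }D.
\end{equation}
In the same way,
\begin{equation}\label{eq:heights}
0\le v[V,a]-v[V,k]\le a-k\qquad\text{for }0<k<a.
\end{equation}

Let $K\subset D$ be compact, and put $K_j=\{d(\cdot,K)\le2^{-j}\}$, with $j$ so large that $K_j\subset D$. For $v=v[\lambda\mathbf 1_{K_j},a]$, estimate \eqref{eq:growth} gives
\[
\mu_v(D)=\lambda\iint_{K_j}(a-v)\le C,
\]
with $C$ independent of $\lambda$ and $j$. By Proposition~\ref{prop:DG}, $v\to a$ uniformly on $K_{j+1}$ as $\lambda\to\infty$. Choose $\lambda_j$ so large that
\begin{equation}\label{eq:vj}
v_j:=v[\lambda_j\mathbf 1_{K_j},a]\ge a-2^{-j}\quad\text{on }K_{j+1}.
\end{equation}
By \eqref{eq:compare}, $v_i\le v_j+2^{-j}$ for $i>j$. Hence $v_j$ converges pointwise. Its limit $v_K^a$ is the \emph{potential of $K$ of height $a$}, and
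\begin{equation}\label{eq:below}
v_K^a\le v_j+2^{-j}.
\end{equation}
The same comparison shows that $v_K^a$ is independent of the choice of $\lambda_j$ and increases with $K$.

To pass to the limit in the equation, we use the truncation argument of Boccardo--Murat~\cite{BM92}. Testing with the truncation of $v_i-v_j$ at the levels $\pm\delta$ gives
\[
\iint_{\{|v_i-v_j|<\delta\}}\bigl(A(\nabla v_i)-A(\nabla v_j)\bigr)\cdot\nabla(v_i-v_j)\le C\delta.
\]
By \eqref{eq:mono} and \eqref{eq:energy}, the gradients are Cauchy in measure and bounded in $L^p$. Thus $A(\nabla v_j)\to A(\nabla v_K^a)$ in $L^1(D)$. It follows that $v_K^a$ is a supersolution whose Riesz measure $\mu$ is supported in $K$, and
\begin{equation}\label{eq:weak}
\mu_{v_j}\to\mu\ \text{ weakly},\qquad\mu_{v_j}(D)\to\mu(D).
\end{equation}
From now on $v_K^a$ denotes the representative \eqref{eq:rep}. It equals $a$ a.e.\ on $K$ and is $p$-parabolic in $D\setminus K$. By \eqref{eq:below}, it tends to zero at the initial and lateral boundary of $D$.

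\begin{remark}\label{rem:cap}
Let $K$ be a compact subset of an open set $O\subset D$. For $a=1$ and large $j$, the function $v=v_j$ satisfies
\begin{equation}\label{eq:small}
v>\tfrac12\ \text{ on }K,\qquad\supp\mu_v\subset O,\qquad\mu_v(D)\le\cp(O).
\end{equation}
In the other direction, fix $\zeta\in C_0^\infty(D)$ with $0\le\zeta\le1$. By \eqref{eq:energy}, $\E(\zeta v)\to0$ as $\mu_v(D)\to0$, and Lemma~\ref{lem:cacc} gives $\cp(\{\zeta v>1/2\})\to0$. This has two consequences. First, if the Riesz measure of $v_K^1$ vanishes, then $\cp(K)=0$. Second, the null sets do not change if the supremum in Definition~\ref{def:cap} is restricted, as in~\cite{KKKP13}, to functions with zero initial and lateral values whose Riesz measure is supported in $O$.
\end{remark}

\subsection{The height is attained from the future}

\begin{theorem}[Forward limits of potentials]\label{thm:potential}
The potential $v_K^a$ has forward limit $a$ at quasi-every point of $K$.
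\end{theorem}

\begin{proof}
Write $v=v_K^a$. Fix $0<b<k<a$ and put
\[
E=\{z\in K\cap\Good_v:v^+(z)<b\}.
\]
Since $v\le a$ and $\Hn(K\setminus\Good_v)=0$, Lemma~\ref{lem:blowup}(3) reduces the theorem to showing that $\cp(E)=0$. Note that $|E|=0$, because $v^+\ge v=a$ a.e.\ on $K$.

\step{Step 1: On compact subsets of $E$, two heights give the same potential.}
Let $F\subset E$ be compact and $u=v_F^a$. Since $u\le v$, we have $u^+<b$ on $F$. The measure $\mu_u^k$ is supported in $F$, so it vanishes by Proposition~\ref{prop:dom}. Hence
\[
\partial_t\Phi_k(u)\le\dv\bigl(\Phi_k'(u)A(\nabla u)\bigr)\quad\text{in }D.
\]
We have $u<k$ near the initial and lateral boundary. Integration in $x$ therefore gives $\Phi_k(u)=0$, that is, $u\le k$.

Let $u_j^a$ and $u_j^k$ be the approximations \eqref{eq:vj} of $v_F^a$ and $v_F^k$, formed with the same penalty $V_j$. The function $w=u-u_j^k-2^{-j}$ is nonpositive near $F$, since $u\le k$, and also near the initial and lateral boundary. In $D\setminus F$, the chain rule \eqref{eq:chain} gives
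\[
\partial_t(w_+^3)\le\dv\bigl(3w_+^2(A(\nabla u)-A(\nabla u_j^k))\bigr).
\]
Near $F$ both sides vanish, so the inequality holds in $D$. Integrating as before, we find $w\le0$. Thus $v_F^a\le v_F^k$, and \eqref{eq:heights} gives $v_F^a=v_F^k$.

\step{Step 2: The Riesz measure of $v$ does not charge $E$.}
The difference $w_j=u_j^a-u_j^k$ satisfies $\partial_tw_j=\dv G_j+g_j$, where
\[
G_j=A(\nabla u_j^a)-A(\nabla u_j^k),\qquad g_j=V_j(a-k-w_j).
\]
By \eqref{eq:heights}, $0\le w_j\le a-k$ and $g_j\ge0$. By Step~1 and \eqref{eq:weak}, $w_j\to0$ a.e.\ and
\[
\iint_D|g_j|=\mu_{u_j^a}(D)-\mu_{u_j^k}(D)\to0.
\]
Testing with $w_j$ gives $\iint G_j\cdot\nabla w_j\le a\iint g_j\to0$. The energies of $u_j^a$ and $u_j^k$ are bounded, so \eqref{eq:mono} shows that $\nabla w_j\to0$ in $L^p$ and $G_j\to0$ in $L^{p'}$.

Choose $\zeta\in C_0^\infty(D)$ with $0\le\zeta\le1$ and $\zeta=1$ on $F$. Then $\E(\zeta w_j)\to0$, while $\zeta w_j\ge a-k-2^{-j}$ on $F$. Lemma~\ref{lem:cacc} gives $\mu_v(F)=0$. By inner regularity, $\mu_v(E)=0$.

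\step{Step 3: Cover $E$ by an open set of small capacity.}
Put $\sigma=\sigma_v+\mu_v$. By Step~2 there is an open set $O\supset E$ with $\sigma(O)<\eps$. For $z\in E$, choose $\rho$ as in Lemma~\ref{lem:scales} with $Q_\rho=Q_\rho(z)\Subset O$. Let $v_j$ be the approximations of $v$, and put
\[
I_j=\rho^{-p}|\{v_j>k\}\cap Q_\rho|+\mu_{v_j}(\overline Q_{7\rho/8}).
\]
By \eqref{eq:weak} and \eqref{eq:good}, $\limsup_jI_j\le C\sigma(Q_{\rho/10})$. Testing the equation with $(v_j-k)_+$ times the $p$th power of a cutoff function gives
\[
\iint_{\{v_j>k\}\cap Q_{3\rho/4}}|\nabla v_j|^p\le CI_j.
\]
Let $\zeta\in C_0^\infty(Q_{3\rho/4})$ be a standard cutoff function equal to one on $Q_{\rho/2}$, and set $\psi=\zeta\Phi_k(v_j)$. With $\Phi_k$ and its derivatives evaluated at $v_j$, the chain rule gives
\[
\partial_t\psi=\dv\bigl(\zeta\Phi_k'A(\nabla v_j)\bigr)-\Phi_k'A(\nabla v_j)\cdot\nabla\zeta-\zeta\Phi_k''|\nabla v_j|^p+\zeta\Phi_k'\mu_{v_j}+\Phi_k\,\partial_t\zeta.
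\]
Here $\mu_{v_j}$ is a bounded function, and $\Phi_k,\Phi_k',\Phi_k''$ vanish where $v_j\le k$. Hence $\E(\psi)\le CI_j$.

Fix a large $j$. The open set $O_z=\{\psi>\Phi_k(a)/2\}$ contains $K\cap Q_{\rho/2}(z)$ by \eqref{eq:vj}. Since $\sigma(Q_{\rho/10})>0$, Lemma~\ref{lem:cacc} gives
\[
\cp(O_z)\le C\sigma(Q_{\rho/10}(z)),
\]
where $C$ depends only on $n,p,a,b,k$. Select disjoint cylinders $Q_{\rho_i/10}(z_i)$ such that the $Q_{\rho_i/2}(z_i)$ cover $E$. As $E\subset K$, the sets $O_{z_i}$ cover $E$. Therefore $\cp(E)\le C\sigma(O)\le C\eps$.
\end{proof}

\section{The Dirichlet problem}\label{sec:dirichlet}

\subsection{Existence}

\begin{proposition}\label{prop:exist}
There is a set $N$ of capacity zero such that $\uH f$ and $\lH f$ have forward limit $f(z)$ for every $f\in C(\partial\Theta)$ and every $z\in\partial\Theta\setminus N$.
\end{proposition}

\begin{proof}
Let $K$ run through the intersections of $\partial\Theta$ with closed cylinders of rational center and radius, and let $a$ run through the positive integers. Let $N$ be the union of the exceptional sets in Theorem~\ref{thm:potential}.

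Fix $z\in\partial\Theta\setminus N$, $\eps>0$, and a positive integer $a\ge2\osc f$. Choose $R$ with $|f-f(z)|\le\eps$ on $\partial\Theta\cap Q_R(z)$. For small $r$, take one of the sets $K$ with $z\in K\subset Q_r(z)$, and put $v=v_K^a$. By \eqref{eq:growth} and \eqref{eq:energy}, $\iint_Dv^p\le Cr^n$. Apply Proposition~\ref{prop:DG} to $-v$ in cylinders of a fixed radius centered on $\partial\Theta\setminus Q_R(z)$. If $r$ is small enough, it gives $v\le a/2$ in a neighborhood of that set.

The function $h=\eps+a-v$ is $p$-parabolic in $\Theta$, and its lower limit is at least $|f-f(z)|$ at every boundary point. Hence
\[
f(z)-h\le\lH f\le\uH f\le f(z)+h.
\]
Since $z\notin N$, the function $h$ has forward limit $\eps$ at $z$. As $\eps$ is arbitrary, the claim follows.
\end{proof}

\subsection{Uniqueness}

We first construct functions that cut a hidden set off from the boundary.

\begin{lemma}[Cutoff functions]\label{lem:cutoff}
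Let $Z\subset\Theta$ be open and hidden from quasi-every point of $\partial\Theta$. For every $\kappa>0$ there is a continuous $\varphi\ge0$ on $\overline\Theta$ such that $\varphi>1/2$ on $S=\overline Z\cap\partial\Theta$,
\[
\partial_t\varphi=\dv G+g\ \text{ in }\Theta,\qquad g\in L^\infty(\Theta),\qquad g\ge0\ \text{ a.e.\ in }Z,
\]
and $\|\varphi\|_{L^p(\Theta)}+\|\nabla\varphi\|_{L^p(\Theta)}+\|G\|_{L^{p'}(\Theta)}\le\kappa$.
\end{lemma}

\begin{proof}
Let $N$ be the exceptional set, let $0<\eps<1$, and choose an open $O\supset N$ with $\cp(O)<\eps$. Truncated paraboloids are open, so $\overline Z$ is hidden from every point of $S\setminus N$. By Lemma~\ref{lem:cone}, $S\setminus N$ is covered by horizontal graphs $\Gamma_1,\Gamma_2,\ldots\subset S$ with $L=1$.

\step{Step 1: Cover one graph by flat cylinders.}
Fix $i$ and put $\theta=2^{-i}\eps$. The sets
\[
\Gamma_{i,l}=\{z\in\Gamma_i:\overline Z\cap P_\theta(z)\cap Q_{1/l}(z)=\emptyset\},\qquad l\ge1,
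\]
are compact, increase with $l$, and cover $\Gamma_i\setminus N$. Put $\Gamma_{i,0}=\emptyset$. The projections $X_l\subset\R^n$ of $\Gamma_{i,l}\setminus\Gamma_{i,l-1}$ are disjoint Borel subsets of $B$. Cover $X_l$ by countably many balls $B_r(x)$ with $x\in X_l$, $r<1/(4l)$, and $\sum r^n\le C(|X_l|+2^{-l})$.

For such a ball, let $z=(x,t)$ be the point of $\Gamma_{i,l}$ above $x$, and put $\tau=\theta(2r)^p$. If $z'=(x',t')\in\Gamma_{i,l}$ and $|x'-x|<r$, then $d(z,z')<r$ by \eqref{eq:graph}. Thus neither point lies in the paraboloid $P_\theta$ of the other, and $|t'-t|\le\theta|x'-x|^p<\tau$. Consequently, the open cylinders
\begin{equation}\label{eq:flat}
B_r(x)\times(t-\tau,t+\tau)
\end{equation}
obtained for all $l$ cover $\Gamma_i\setminus N$, and their radii satisfy $\sum r^n\le C$ with $C$ independent of $i$ and $\eps$.

To each cylinder \eqref{eq:flat} attach the Lipschitz function
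\[
\phi(y,s)=\chi\Bigl(\frac{|y-x|}r\Bigr)\chi\Bigl(\frac{|s-t|}\tau\Bigr),\qquad\chi(\lambda)=\min\{1,(2-\lambda)_+\}.
\]
It equals one on \eqref{eq:flat}. Its time derivative is negative only where $|y-x|<2r$ and $\tau<s-t<2\tau$. This region lies in $P_\theta(z)\cap Q_{4r}(z)$ and hence misses $Z$. Moreover,
\[
\iint\bigl(\phi^p+|\nabla\phi|^p\bigr)\le C\theta r^n.
\]
The sum of these integrals over all cylinders and all $i$ is at most $C\eps$.

\step{Step 2: Add the exceptional set.}
The compact set $S$ is covered by $O$ and finitely many cylinders \eqref{eq:flat}. Let $\varphi_0$ be the maximum of the corresponding functions $\phi$. Then $\partial_t\varphi_0\ge0$ a.e.\ in $Z$ and $\iint(\varphi_0^p+|\nabla\varphi_0|^p)\le C\eps$. The part of $S$ outside these cylinders is a compact subset of $O$. Choose $v$ for it as in \eqref{eq:small}, and set
\[
\varphi=\varphi_0+v,\qquad G=A(\nabla v),\qquad g=\partial_t\varphi_0+\mu_v.
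\]
By \eqref{eq:energy}, all requirements hold when $\eps$ is small.
\end{proof}

\begin{lemma}[Energy inequality]\label{lem:energy}
Let $w\in C(\Theta)$ be bounded, with $|\nabla w|\in L^p_{\rm loc}$ and $\partial_tw=\dv Y+h$, where $|Y|\in L^{p'}_{\rm loc}$ and $h\in L^\infty(\Theta)$. Assume that $Z=\{w>0\}$ is hidden from quasi-every point of $\partial\Theta$, and that
\begin{equation}\label{eq:structure}
|\nabla w|^p+|Y|^{p'}\le C_0\,Y\cdot\nabla w+h_0\quad\text{a.e.\ in }Z
\end{equation}
for some $C_0>0$ and $0\le h_0\in L^1(Z)$. Then
\[
\iint_\Theta w_+\bigl(|\nabla w|^p+|Y|^{p'}\bigr)<\infty
\qquad\text{and}\qquad
2\iint_\Theta w_+\,Y\cdot\nabla w\le\iint_\Theta w_+^2h.
\]
\end{lemma}

\begin{proof}
Take $\varphi$ from Lemma~\ref{lem:cutoff} with $\kappa\le1$, and put $\eta=(1-2\varphi)_+$. The set where $w_+\eta>0$ has compact closure in $\Theta$, so
\[
I=\iint w_+\eta^m\bigl(|\nabla w|^p+|Y|^{p'}\bigr)<\infty.
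\]
Apply \eqref{eq:chain} to $\Psi(w,\varphi)=w_+^3\eta^m$ and integrate over $\Theta$. This gives
\begin{align*}
6\iint w_+\eta^m\,Y\cdot\nabla w={}&3\iint w_+^2\eta^mh-2m\iint w_+^3\eta^{m-1}g\\
&+6m\iint w_+^2\eta^{m-1}(Y\cdot\nabla\varphi+G\cdot\nabla w)-4m(m-1)\iint w_+^3\eta^{m-2}G\cdot\nabla\varphi.
\end{align*}
The term containing $g$ is nonpositive. By H\"older's inequality and the choice of $m$, the second line is at most $C\kappa(I^{1/p'}+I^{1/p}+\kappa)$. Hence
\begin{equation}\label{eq:energy-cut}
6\iint w_+\eta^m\,Y\cdot\nabla w\le3\iint w_+^2\eta^mh+C\kappa(1+I).
\end{equation}
Together with \eqref{eq:structure}, this gives $I\le C+C\kappa I$. Thus $I$ stays bounded as $\kappa\to0$. Along a sequence $\kappa\to0$ we have $\eta\to1$ a.e. Fatou's lemma proves the first assertion, and dominated convergence in \eqref{eq:energy-cut} proves the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dirichlet}]
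By Proposition~\ref{prop:exist}, both Perron solutions have the required forward limits. It remains to compare two bounded $p$-parabolic functions $u$ and $v$ that have forward limit $f$ quasi-everywhere. Let $\eps>0$, and choose $F\in C_0^\infty(\R^{n+1})$ with $|F-f|<\eps$ on $\partial\Theta$.

\step{Step 1: The energy is finite away from the datum.}
Apply Lemma~\ref{lem:energy} with
\[
w=u-F-\eps,\qquad Y=A(\nabla u),\qquad h=-\partial_tF.
\]
The function $w$ has a negative forward limit quasi-everywhere, so $\{w>0\}$ is hidden as required. Condition \eqref{eq:structure} holds with a constant $h_0$, because $Y\cdot\nabla w\ge\frac12|\nabla u|^p-C$. The same argument applies to $F-v-\eps$. We conclude that
\begin{equation}\label{eq:finite}
\iint_{\{u>F+2\eps\}}|\nabla u|^p+\iint_{\{v<F-2\eps\}}|\nabla v|^p<\infty.
\end{equation}

\step{Step 2: Compare the solutions.}
Now take
\[
w=e^{-t}(u-v-4\eps),\qquad Y=e^{-t}\bigl(A(\nabla u)-A(\nabla v)\bigr),\qquad h=-w.
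\]
Again $Z=\{w>0\}$ is hidden from quasi-every boundary point. At each point of $Z$, either $u>F+2\eps$ or $v<F-2\eps$. By \eqref{eq:finite}, $\min\{|\nabla u|,|\nabla v|\}^p$ is integrable over $Z$, so \eqref{eq:structure} follows from \eqref{eq:mono}. Lemma~\ref{lem:energy} gives
\[
0\le2\iint w_+\,Y\cdot\nabla w\le-\iint w_+^3.
\]
Thus $u\le v+4\eps$. Letting $\eps\to0$ and interchanging $u$ and $v$ gives $u=v$.
\end{proof}

\subsection{The Kellogg property}

\begin{proof}[Proof of Theorem~\ref{thm:kellogg}]
Let $f_1,f_2,\ldots$ be continuous functions on $\overline\Theta$ whose restrictions are dense in $C(\partial\Theta)$. For integers $i,l\ge1$, put
\[
Z_{i,l}=\{z\in\Theta:|\uH f_i(z)-f_i(z)|>1/l\},\qquad S_{i,l}=\overline{Z_{i,l}}\cap\partial\Theta.
\]
Since $|\uH f-\uH f_i|\le\sup_{\partial\Theta}|f-f_i|$, every irregular point belongs to some $S_{i,l}$. Let $N$ be the set in Proposition~\ref{prop:exist}. Then $Z_{i,l}$, and hence its closure, is hidden from each point of $\partial\Theta\setminus N$. Lemma~\ref{lem:cone} therefore applies to $S_{i,l}\setminus N$.
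\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lateral}]
Since $\Hn$-null sets have capacity zero, it suffices to show that every horizontal graph $\{(x,\gamma(x)):x\in X\}$ in $\partial\Theta\cap O$ has $|X|=0$. Otherwise, some line parallel to the $x_n$-axis meets $X$ in a set of positive length. Let $x$ be a density point of that set, and let $\eps>0$. Any other point $y$ of the set, sufficiently close to $x$, is joined to $x$ by a monotone chain of points of the set with steps at most $\eps|x-y|$. Summing \eqref{eq:graph} along the chain gives
\[
|\gamma(x)-\gamma(y)|\le L\eps^{p-1}|x-y|^p.
\]
Since $x'=y'$, the hypothesis gives $|x-y|\le C|\gamma(x)-\gamma(y)|^{1/p}$. These inequalities are incompatible for small $\eps$.
\end{proof}

\section{Removable sets and sharpness}\label{sec:removable}

Theorem~\ref{thm:jumps} and (D2) show that, for every bounded supersolution $u$,
\begin{equation}\label{eq:carried}
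\mu_u(E\setminus J_u)=0\qquad\text{if $E$ is a Borel set of $\sigma$-finite $\Hn$ measure}.
\end{equation}
The remaining ingredient is a trace estimate on horizontal graphs.

\begin{lemma}\label{lem:trace}
A horizontal graph $\Gamma\subset D$ with $\Hn(\Gamma)>0$ has positive capacity.
\end{lemma}

\begin{proof}
Write $\Gamma=\{(x,\gamma(x)):x\in X\}$, so that $|X|>0$, and put $\delta(x)=\dist(x,X)$. Extend $\gamma$ to $\R^n$ by
\[
\gamma(x)=\min_{y\in X}\{\gamma(y)+2^{p+1}L|x-y|^p\}.
\]
Comparing a minimizer $y$ with a point of $X$ nearest to $x$ and using \eqref{eq:graph}, we get $|x-y|^p\le2\delta(x)^p$. Hence $\gamma$ is locally Lipschitz and $|\nabla\gamma|\le C\delta^{p-1}$ a.e.

Choose $\zeta\in C_0^\infty(D)$ with $0\le\zeta\le1$ and $\zeta=1$ near $\Gamma$. For small $\eps>0$, put
\[
\phi(x,t)=\zeta(x,t)\min\Bigl\{1,\Bigl(1-\frac{t-\gamma(x)}{(\delta(x)+\eps)^p}\Bigr)_+\Bigr\}.
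\]
The spatial gradient of the second factor is at most $C/(\delta+\eps)$, and it vanishes outside a time interval of length $(\delta+\eps)^p$. Thus $\|\nabla\phi\|_{L^p}\le C$ independently of $\eps$.

Let $O\supset\Gamma$ be open, and take $v$ as in \eqref{eq:small} with $K=\Gamma$. Testing its equation with $\phi$ gives
\[
\int_X\frac1{\eps^p}\int_{\gamma(x)}^{\gamma(x)+\eps^p}v\,dt\,dx\le\mu_v(D)+C\|\nabla v\|_{L^p}^{p-1}+C\|v\|_{L^1}.
\]
For small $\eps$ the left-hand side is at least $|X|/2$. By \eqref{eq:energy} and \eqref{eq:small}, $\cp(O)$ is bounded below by a positive constant independent of $O$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:removable}]
Note that $|K|=0$. Let $v=v_K^1$. If (2) holds, then $\mu_v=0$. If (3) holds, then $\Hn(K\cap J_v)=0$ by Theorem~\ref{thm:jumps}, and \eqref{eq:carried} again gives $\mu_v=0$. In both cases (1) follows from Remark~\ref{rem:cap}.

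Assume (1). Lemma~\ref{lem:trace}, applied to $K\cap\Gamma$, gives (3). To prove (2), let $u$ be bounded and $p$-parabolic in $O\setminus K$. Choose an open set $O'$ with $K\subset O'\Subset O\cap D$, and let $\tilde u$ be the Perron solution in $O'$ with datum $u$. Put $\Theta=O'\setminus K$, and let $f=u$ on $\partial O'$ and $f=0$ on $K$. Both $u$ and $\tilde u$ have forward limit $f$ quasi-everywhere on $\partial\Theta$. By Theorem~\ref{thm:dirichlet}, they agree in $\Theta$, so $\tilde u$ extends $u$ across $K$.
\end{proof}

\begin{proposition}[Sharpness of the Kellogg property]\label{prop:sharp}
If $\Gamma\subset D$ is a horizontal graph with $\Hn(\Gamma)>0$, then the points of $\Gamma$ that are irregular for $D\setminus\Gamma$ form a set of positive capacity. Moreover, $\Gamma$ can be chosen so that this set is not contained in the union of countably many time slices and a set of capacity zero.
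\end{proposition}

\begin{proof}
Let $v=v_\Gamma^1$. By Lemma~\ref{lem:trace} and Remark~\ref{rem:cap}, $\mu_v\ne0$. Hence \eqref{eq:carried} gives
\[
\cp(\Gamma\cap J_v)\ge\mu_v(\Gamma\cap J_v)>0.
\]
Let $f=1$ on $\Gamma$ and $f=0$ on $\partial D$. The functions $v_j+2^{-j}$ from \eqref{eq:vj} belong to the upper Perron class of $f$ in $D\setminus\Gamma$, so $\uH f\le v$ a.e. If $z\in\Gamma$ is regular, then \eqref{eq:rep} gives $v(z)=1$, and so $z\notin J_v$. Thus every point of $\Gamma\cap J_v$ is irregular.

For the second assertion, let $X_1\subset[0,1]$ be a nowhere dense compact set of positive length, with bounded complementary intervals $I_l$. For $s\in X_1$, put $\gamma(s)=\sum_{I_l\subset[0,s]}|I_l|^p$. Then
\[
0<\gamma(s')-\gamma(s)\le(s'-s)^p\qquad\text{for }s<s'\text{ in }X_1.
\]
Hence $\{(x,\gamma(x_1)):x\in X_1\times[0,1]^{n-1}\}$ is a horizontal graph of positive measure, which lies in $D$ after a translation and a dilation $(x,t)\mapsto(\lambda x,\lambda^pt)$. Each of its time slices is $\Hn$-null and therefore has capacity zero.
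\end{proof}

\begin{thebibliography}{KKKP13}
\footnotesize

\bibitem[AFP00]{AFP00} L.~Ambrosio, N.~Fusco and D.~Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford Univ. Press, 2000.

\bibitem[AKP15]{AKP15} B.~Avelin, T.~Kuusi and M.~Parviainen, Variational parabolic capacity, \emph{Discrete Contin. Dyn. Syst.} 35 (2015), 5665--5688.

\bibitem[AP26a]{AP26a} B.~Avelin and M.~Parviainen, Regularity of soda-can domains for the $p$-parabolic equation, preprint, 2026, arXiv:2610.06497.

\bibitem[AP26b]{AP26b} B.~Avelin and M.~Parviainen, Wiener's criterion and resolutivity for the $p$-parabolic equation, preprint, 2026, arXiv:2610.26466.

\bibitem[AS17]{AS17} B.~Avelin and O.~Saari, Characterizations of interior polar sets for the degenerate $p$-parabolic equation, \emph{J. Evol. Equ.} 17 (2017), 827--848.

\bibitem[BB26]{BB26} A.~Bj\"orn and J.~Bj\"orn, Barriers, Barenblatt solutions and regularity of soda can domains for the heat equation and nonlinear $p$-parabolic equations, \emph{J. Evol. Equ.}, to appear, arXiv:2604.27516.

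\bibitem[BBGP15]{BBGP15} A.~Bj\"orn, J.~Bj\"orn, U.~Gianazza and M.~Parviainen, Boundary regularity for degenerate and singular parabolic equations, \emph{Calc. Var. Partial Differential Equations} 52 (2015), 797--827.

\bibitem[BBS03]{BBS03} A.~Bj\"orn, J.~Bj\"orn and N.~Shanmugalingam, The Perron method for $p$-harmonic functions in metric spaces, \emph{J. Differential Equations} 195 (2003), 398--429.

\bibitem[BM92]{BM92} L.~Boccardo and F.~Murat, Almost everywhere convergence of the gradients of solutions to elliptic and parabolic equations, \emph{Nonlinear Anal.} 19 (1992), 581--597.

\bibitem[Dav98]{Dav98} G.~David, Unrectifiable $1$-sets have vanishing analytic capacity, \emph{Rev. Mat. Iberoam.} 14 (1998), 369--479.

\bibitem[DiB93]{DiB93} E.~DiBenedetto, \emph{Degenerate Parabolic Equations}, Springer, 1993.

\bibitem[DGV12]{DGV12} E.~DiBenedetto, U.~Gianazza and V.~Vespri, \emph{Harnack's Inequality for Degenerate and Singular Parabolic Equations}, Springer, 2012.

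\bibitem[Doo84]{Doob84} J.~L.~Doob, \emph{Classical Potential Theory and Its Probabilistic Counterpart}, Springer, 1984.

\bibitem[DPP03]{DPP03} J.~Droniou, A.~Porretta and A.~Prignet, Parabolic capacity and soft measures for nonlinear equations, \emph{Potential Anal.} 19 (2003), 99--161.

\bibitem[HN19]{HN19} W.~Hansen and I.~Netuka, Semipolar sets and intrinsic Hausdorff measure, \emph{Potential Anal.} 51 (2019), 49--69.

\bibitem[HW83]{HW83} L.~I.~Hedberg and T.~H.~Wolff, Thin sets in nonlinear potential theory, \emph{Ann. Inst. Fourier (Grenoble)} 33 (1983), 161--187.

\bibitem[Kil89]{Kil89} T.~Kilpel\"ainen, Potential theory for supersolutions of degenerate elliptic equations, \emph{Indiana Univ. Math. J.} 38 (1989), 253--275.

\bibitem[KL96]{KL96} T.~Kilpel\"ainen and P.~Lindqvist, On the Dirichlet boundary value problem for a degenerate parabolic equation, \emph{SIAM J. Math. Anal.} 27 (1996), 661--683.

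\bibitem[KKKP13]{KKKP13} J.~Kinnunen, R.~Korte, T.~Kuusi and M.~Parviainen, Nonlinear parabolic capacity and polar sets of superparabolic functions, \emph{Math. Ann.} 355 (2013), 1349--1381.

\bibitem[Lia21]{Liao21} N.~Liao, Regularity of weak supersolutions to elliptic and parabolic equations: lower semicontinuity and pointwise behavior, \emph{J. Math. Pures Appl.} 147 (2021), 179--204.

\bibitem[Lio69]{Lio69} J.-L.~Lions, \emph{Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}, Dunod, 1969.

\bibitem[Mat22]{Mat22} P.~Mattila, Parabolic rectifiability, tangent planes and tangent measures, \emph{Ann. Fenn. Math.} 47 (2022), 855--884.

\bibitem[MS25]{MS25} K.~Moring and C.~Scheven, On notions of $p$-parabolic capacity and applications, \emph{Potential Anal.} 63 (2025), 895--946.

\bibitem[Pie83]{Pie83} M.~Pierre, Parabolic capacity and Sobolev spaces, \emph{SIAM J. Math. Anal.} 14 (1983), 522--533.

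\bibitem[TW85]{TW85} S.~J.~Taylor and N.~A.~Watson, A Hausdorff measure classification of polar sets for the heat equation, \emph{Math. Proc. Cambridge Philos. Soc.} 97 (1985), 325--344.

\end{thebibliography}

\end{document}
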